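# Strange nonchaotic attractors of analytic cocycles are filled in

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimal set of a nonuniformly hyperbolic analytic quasiperiodic $SL(2,\mathbb R)$ cocycle has connected fibres. This holds for every irrational frequency on the circle and for Diophantine frequencies on higher-dimensional tori, with no large-coupling assumption. It answers, in this class, a question of Herman from 1983. The minimal set is either the whole space or a filled-in pinched strip. For one-frequency Schrödinger cocycles with positive Lyapunov exponent, the strip occurs exactly at the edges of spectral gaps. We also prove the filled-in property under combined random and quasiperiodic forcing.

## 1. Introduction

Sturman and Stark [SS] showed that a compact invariant set of a quasiperiodically forced system is a finite union of continuous graphs if all its invariant measures have negative fibre Lyapunov exponents. Jäger and Keller [JK12] extended this to combined random and deterministic forcing. These theorems leave out the *strange nonchaotic attractors*: invariant graphs that have a negative exponent but are not continuous. We determine their closures for analytic projective cocycles.

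Let $\theta\mapsto\theta+\alpha$ be a minimal translation of $\mathbb T^d$, and let $A:\mathbb T^d\to SL(2,\mathbb R)$ be continuous. Put

$$A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),\qquad L=\lim_n\frac1n\int\log\|A_n\|,$$

$$f(\theta,x)=(\theta+\alpha,A(\theta)x)\quad\text{on }\mathbb T^d\times\mathbb P^1.$$

We identify $\mathbb P^1$ with $\mathbb R/\mathbb Z$. If $L>0$, then $f$ has exactly two ergodic measures $\mu^u,\mu^s$. They are carried by the graphs of the unstable and stable Oseledets directions $u,s$.

Suppose also that $A$ is not uniformly hyperbolic. Then $u$ is a strange nonchaotic attractor, and $f$ has a unique minimal set [He]:

$$K=\operatorname{supp}\mu^u=\operatorname{supp}\mu^s .$$

Indeed, by the semi-uniform ergodic theorem [SS], a compact invariant set carrying only one of the two measures would force uniform exponential growth of $\|A_n\|$.

Three questions about this picture are long-standing.

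1. Are the fibres $K_\theta$ connected, that is, is $K$ *filled in*? This was asked by Herman [He, p. 482].
2. Jäger and Keller [JK06] proved that a $C^2$ forced circle diffeomorphism without invariant strips is transitive. Is it minimal? This is recorded as open in [BCJL], even for analytic maps and for cocycles.
3. For $d=1$, does the attractor have box dimension 2 and information dimension 1, as conjectured by Ding, Grebogi and Ott [DGO]?

### Previous results

The positive answers known to us are perturbative and need arithmetic conditions on $\alpha$.

- Bjerklöv [B07] answered Herman's question for a class of Schrödinger cocycles at the lowest energy, with large coupling and Diophantine frequency.
- Jäger [J] proved the filled-in property for pinched skew products with large parameter. Fuhrmann, Gröger and Jäger [FGJ] proved it, together with the dimension formulas, for an open class of non-smooth saddle-node bifurcations.
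- Bjerklöv [B15] treated $C^2$ potentials with exactly two critical points, both nondegenerate, at large coupling and Diophantine frequency. He proved that $f$ is minimal exactly at the spectral energies that are not gap edges.

Without a large parameter, the classifications in [BjJ, BCJL] describe only the generic fibres of $K$. For general nonlinear forced homeomorphisms, the filled-in property can fail [BCJL, HJ].

### New results

**Theorem A.** *Let $A$ be real analytic and not uniformly hyperbolic, with $L>0$. Assume that either*

- *$d=1$ and $\alpha$ is any irrational number, or*
- *$d\ge2$ and $\|k\cdot\alpha\|_{\mathbb T}\ge c|k|^{-d-1}$ for all $k\in\mathbb Z^d\setminus\{0\}$, a condition of full measure.*

*Then every fibre of $K$ is connected, and exactly one of the following holds.*

1. *The map $f$ is minimal.*
2. *The set $K$ is a filled-in pinched strip. That is, every $K_\theta$ is a proper closed arc, which is a point for generic $\theta$ and has endpoints $u(\theta),s(\theta)$ for almost every $\theta$.*

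*In case 2, $A$ is homotopic to a constant and the fibred rotation number of $f$ lies in $\alpha\cdot\mathbb Z^d$ modulo 1. In both cases the graph of $u$ has box dimension $d+1$, while $\mu^u$ is exact dimensional of dimension $d$.*

This answers all three questions for the cocycles in the theorem.

With one frequency we can also decide which case occurs. Call a continuous family of cocycles $A^t$, with $A^0=A$, *monotone* if $A^t(\theta)x$ is nondecreasing and $A_2^t(\theta)x$ is strictly increasing in $t$, for all $(\theta,x)$. Examples are $A$ followed by rotation through the angle $t$, and Schrödinger cocycles as functions of the energy.

**Theorem B.** *Let $d=1$, let $\alpha$ be irrational, and let $A$ be analytic with $L>0$.*

*(a) For every $\theta$, $\limsup_n\frac1n\log\|A_n(\theta)\|=L$.*

*(b) In case 2 of Theorem A, the restriction of $f$ to the complement of $K$ is topologically conjugate to $(\theta,y)\mapsto(\theta+\alpha,y-1)$ on $\mathbb T\times\mathbb R$.*

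*(c) Let $A^t$ be a monotone family. Then $f$ fails to be minimal if and only if $A^t$ is uniformly hyperbolic for all small $t>0$ or for all small $t<0$.*

By Johnson's theorem [Jo], the spectrum of a quasiperiodic Schrödinger operator is the set of energies at which its cocycle is not uniformly hyperbolic. Hence:

**Corollary.** *Let $V:\mathbb T\to\mathbb R$ be analytic, let $\alpha$ be irrational, and suppose $A=\begin{pmatrix}E-V&-1\\1&0\end{pmatrix}$ has $L>0$. Then $f$ is minimal if and only if $E$ is in the spectrum and is not an endpoint of a bounded or unbounded gap. At such endpoints $K$ is a filled-in pinched strip.*

In particular this covers the Harper map, $V=2\lambda\cos2\pi\theta$, for all $\lambda>1$, all irrational $\alpha$ and all $E$.

Our last result is in the setting of [JK12]. Let $(\Omega,\mathbf P,\vartheta)$ be an invertible measure-preserving system such that $\mathbf P\times\mathrm{Leb}$ is ergodic for $(\omega,\theta)\mapsto(\vartheta\omega,\theta+\alpha)$. Let $A(\omega,\theta)\in SL(2,\mathbb R)$ be measurable in $\omega$, with uniformly bounded holomorphic extensions in $\theta$ to a fixed strip. Let $K(\omega)$ be the support of the graph measure of $u(\omega,\cdot)$.

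**Theorem C.** *Suppose there are $\lambda>0$ and $\sigma>1/2$ such that, for all large $n$,*

$$(\mathbf P\times\mathrm{Leb})\{\|A_n\|<e^{\lambda n}\}\le e^{-n^\sigma}.$$

*Then almost surely every fibre of $K(\omega)$ is connected. Either $K(\omega)$ is almost surely the graph of a continuous function, or it almost surely has positive Lebesgue measure.*

By Gorodetski and Kleptsyn [GK], the hypothesis holds for i.i.d. noise $A=A(\omega_0,\theta)$ under their nondegeneracy condition: for no $\theta$ are there probability measures $\nu_1,\nu_2$ on $\mathbb P^1$ with $A(\omega_0,\theta)_*\nu_1=\nu_2$ almost surely.

We do not treat nonlinear fibre maps, finite smoothness, or $L=0$.

**Method.** A disconnected fibre produces a point at which $s$ jumps at every scale. With one frequency, we show that near every point there are arbitrarily small scales at which $s$ is almost constant. In the other cases, we show that a jump forces large deviations of $\|A_n\|$ on a set of length $e^{-C\sqrt n}$, and we then rule this out. The subharmonic and semialgebraic tools come from [BG, GS, BJ].

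## 2. Preliminaries

Directions are represented by unit vectors. The positive constants $C,c$ may change from line to line.

Fix $0<h<1$ and $M\ge1$ such that $A$ is holomorphic near $\{|\operatorname{Im}z|\le h\}$, with $\|A\|\le e^M$ there. Define

$$W_n=\log\|A_n\|,\qquad D_n=nL-W_n .$$

The function $W_n$ is subharmonic in each variable. It satisfies $0\le W_n\le Mn$ and $\int W_n\ge nL$.

By the semi-uniform ergodic theorem, for each $\delta>0$ there is $p$ with $W_p<p(L+\delta)$ on $\mathbb T^d$, and hence on a complex neighbourhood. Subadditivity then gives numbers $0\le\beta_n=o(n)$ such that

$$W_j(z)\le jL+\beta_n\qquad(0\le j\le n,\ |\operatorname{Im}z|\le h/n).\tag{1}$$

Submultiplicativity and Cauchy's estimate give, for real phases,

$$D_n(\theta+j\alpha)\le D_m(\theta)+2\beta_k\qquad(0\le j\le m-n\le k),\tag{2}$$

$$\|A_n(\theta)-A_n(\theta')\|\le Cn\,e^{nL+\beta_n}|\theta-\theta'|.\tag{3}$$

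For a real matrix $P\neq0$ and unit vectors $s,v$, expanding $v$ in the basis $s,s^\perp$ gives

$$\|Ps\|\le\varepsilon\|P\|\quad\Longrightarrow\quad\left|\frac{\|Pv\|}{\|P\|}-|\det(s,v)|\right|\le2\varepsilon.\tag{4}$$

Let $s_j$ be the most contracted direction of $A_j(\theta)$, so that $s=\lim s_j$. Since $\|A_{j+1}s_j\|\le e^{M-W_j}$, we have $|\det(s_j,s_{j+1})|\le e^{M-W_j-W_{j+1}}$. Summing, for any $\lambda>0$,

$$W_j(\theta)\ge\lambda j\ \text{ for all }j\ge n\quad\Longrightarrow\quad\|A_n(\theta)s(\theta)\|\le C_\lambda e^{-2\lambda n}\|A_n(\theta)\|.\tag{5}$$

This implication holds for any product of $SL(2,\mathbb R)$ matrices of norm at most $e^M$.

Put $\kappa=L/10$. Call $\theta$ **$n$-regular** if $D_j(\theta)\le\kappa j$ for all $j\ge n$. For large $n$, (1) and (5) show that such a point satisfies

$$\|A_n(\theta)s(\theta)\|\le e^{-Ln/2}.\tag{6}$$

Let $\phi$ be a measurable $\mathbb P^1$-valued function of a real variable. Call $t$ a **jump point** of $\phi$ if there are disjoint closed arcs $X,Y$ and $r_0>0$ such that, for all $r\le r_0$, both $\phi^{-1}X$ and $\phi^{-1}Y$ occupy measure at least $r/4$ in $[t-r,t+r]$.

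**Lemma 1.** *Suppose the support of the graph measure of $\phi:\mathbb T^d\to\mathbb P^1$ has a disconnected fibre. Then, for some coordinate direction, a positive-measure set of lines in that direction carry jump points of $\phi$. These points can be taken in one small cube, with common $X,Y,r_0$.*

*Proof.* Choose two directions outside the fibre that separate it. By compactness, there are a small cube $Q$ and disjoint closed arcs $X,Y$ such that $\phi\in X\cup Y$ almost everywhere on $Q$, and each arc is taken with positive measure. By Fubini's theorem, both arcs are taken with positive measure on a positive-measure set of segments of $Q$ in some coordinate direction.

On such a segment, the density theorem and continuity give a compact interval $J_0$ in which $\phi^{-1}X$ has density exactly $1/2$. Sliding an interval of half the length across $J_0$ gives $J_1\subset J_0$ with the same density. Continue in this way, and let $\{t\}=\bigcap J_i$.

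If $r\le|J_0|$, then $[t-r,t+r]$ contains some $J_i$ of length at least $r/2$. So $t$ is a jump point. Shrinking the set of lines makes $r_0$ uniform. ∎

Write $e(t)=e^{2\pi it}$.

**Lemma 2.** *Let $w$ be 1-periodic and subharmonic on $|\operatorname{Im}z|<h$, with $0\le w\le M$. There is a positive measure $\nu$ on $\mathbb C$, of mass at most $C_*$, such that for every $0<\rho\le1/2$ we have on $\mathbb T$*

$$w=w_\rho-g_\rho,\qquad g_\rho(t)=\int\log^+\frac{\rho}{|e(t)-\zeta|}\,d\nu(\zeta),$$

*with $\operatorname{Var}w_\rho\le C\log(1/\rho)$ and $\operatorname{Lip}w_\rho\le C/\rho$. The constants depend only on $M$ and $h$.*

*Proof.* Regard $w$ as a function on an annulus. Let $\nu$ be its Riesz measure restricted to $|\operatorname{Im}z|\le h/2$. Integration against a cutoff function bounds the mass of $\nu$.

The function $H=w-\int\log|\cdot-\zeta|\,d\nu$ is harmonic on the smaller annulus, with bounded $L^1$ norm. Its gradient is therefore bounded on the unit circle. Take

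$$w_\rho(t)=H(e(t))+\int\log\max(|e(t)-\zeta|,\rho)\,d\nu(\zeta).\qquad∎$$

## 3. One frequency

In this section $d=1$, and $q$ denotes a large continued-fraction denominator of $\alpha$. The first lemma is a version of the estimates in [GS, BJ].

**Lemma 3.** *There is $C_0\ge1$ such that for all $n\ge1$ and $S\ge0$,*

$$D_n(\theta)\le C_0(1+n/q)(S+\log q)+2\beta_q$$

*outside a set of measure at most $e^{-S}$.*

*Proof.* Apply Lemma 2 to $w=W_{n+q}/(n+q)$, with $\rho=1/(2q)$. Since $\int w_\rho\ge L$, the Denjoy–Koksma inequality gives

$$\sum_{0\le j<q}w_\rho(\theta-j\alpha)\ge qL-C\log q.$$

The points $j\alpha$, $0\le j<q$, are $\rho$-separated. So at most one term is nonzero in

$$\psi(\theta,\zeta)=\sum_{0\le j<q}\log^+\frac\rho{|e(\theta-j\alpha)-\zeta|}.$$

Consequently $\int e^{\psi/2}d\theta\le1+Cq\rho\le C$. By Jensen's inequality, the function $G=\int\psi\,d\nu=\sum_jg_\rho(\theta-j\alpha)$ satisfies $\int e^{G/(2C_*)}d\theta\le C$. Thus $G\le C(S+1)$ outside a set of measure $e^{-S}$.

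Outside that set, some $j<q$ satisfies $w(\theta-j\alpha)\ge L-C_0(S+\log q)/q$. Now apply (2). ∎

**Lemma 4.** *There is $c_0\in(0,L)$ with the following property. For every $\varepsilon>0$, all sufficiently large $q$, and all $n\in[\varepsilon q,q]$, the points that are not $n$-regular have measure at most $e^{-c_0n}$.*

It will matter that $c_0$ does not depend on $\varepsilon$.

*Proof.* Put $\kappa'=\kappa/10$ and $c_1=\kappa'/(4C_0)$. Lemma 3 with $S=c_1\min(j,q)$ gives, for large $q$,

$$|\{D_j>\kappa'j\}|\le e^{-c_1\min(j,q)}\qquad(j\ge\varepsilon q).\tag{7}$$

The indices $n\le j\le q$ therefore contribute measure at most $qe^{-c_1n}$.

Let $q<q'$ be any large consecutive denominators. We claim that, outside a set of measure $Cqe^{-c_1q}$, we have $D_j\le\kappa j$ for all $j\in[q,q']$. Summing over denominators then proves the lemma with $c_0=c_1/2$.

By (2), it suffices to find for each such $j$ an index $j'\in[j,2j]$ with $D_{j'}\le4\kappa'j'$.

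For $j\ge e^{-4Mq}q'$, take $j'$ to be a power of two. Only $O(q)$ powers of two are involved, and (7) applies to each.

For smaller $j$ we use multiples of $q$. By (7), we may assume $D_q(\theta)\le\kappa'q$ and $D_{2q}(\theta)\le2\kappa'q$. Put $B_i=A_q(\theta+iq\alpha)$. For $1\le i\le e^{-4Mq}q'$, Cauchy's estimate gives $\|B_i-B_0\|\le Ce^{-3Mq}$, and hence $\|B_i^{-1}B_{i-1}\|\le2$. The Cayley–Hamilton theorem gives

$$A_{(i+1)q}=(\operatorname{tr}B_i)A_{iq}-B_i^{-1}B_{i-1}A_{(i-1)q}.$$

The case $i=1$ and (1) imply $|\operatorname{tr}B_1|\ge e^{q(L-3\kappa')}$. The other traces differ from this one by at most 1. Starting from $\|A_q\|\ge\|A_0\|$, induction gives

$$\|A_{(i+1)q}\|\ge(|\operatorname{tr}B_i|-2)\|A_{iq}\|\ge e^{q(L-4\kappa')}\|A_{iq}\|.$$

Thus $j'=q\lceil j/q\rceil$ works. ∎

The next lemma has no exceptional phases. Together with (1), it proves Theorem B(a).

**Lemma 5.** *For every $\eta>0$ there is $\varepsilon>0$ such that, for all large $q$ and every $\theta$, some $n\in[\varepsilon q,q]$ satisfies $D_n(\theta)\le\eta n$.*

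*Proof.* For an integer interval $I=[a,b)\subset[0,q)$ and $S\ge S_*=\log(q/h)$, define

$$\Delta_I(S)=|I|L-\max_{|z-\theta|\le e^{-S}}W_{|I|}(z+a\alpha).$$

These functions have four properties.

- By the three-circles theorem, $\Delta_I$ is concave.
- By (1), $\Delta_I\ge-\beta_q$.
- By submultiplicativity, $\sum_I\Delta_I\le\Delta_{[0,q)}$ for any partition of $[0,q)$ into intervals.
- By Lemma 3, $\Delta_{[0,q)}(S)\le2C_0S+o(q)$, since the disc contains a real interval of length $2e^{-S}$.

Fix $\tau\in(0,1/2)$ and an integer $m\ge1$. Set $n_i=\lceil\tau^iq\rceil$ and $S_0=n_m$. Partition $[0,q)$ into $[0,n_m)$ and the $m$ intervals $[n_{i+1},n_i)$. One of the latter, say $I=[n_{i+1},n_i)$, satisfies

$$\Delta_I(S_0)\le2C_0S_0/m+o(q).$$

Put $S_1=2Mn_i\ge S_0$. The ratio $\Lambda=(S_1-S_*)/(S_0-S_*)$ equals $S_1/S_0+o(1)$ and is bounded as $q\to\infty$. Concavity gives

$$\Delta_I(S_1)\le\Lambda\Delta_I(S_0)+(\Lambda-1)\beta_q\le2C_0S_1/m+o(q).$$

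On the disc of radius $e^{-S_1}$, the matrix $A_{|I|}(z+n_{i+1}\alpha)$ varies by at most 1, by Cauchy's estimate. Its norm is at least 1. So its log-norm at the centre is within $\log2$ of the maximum.

The first $n_{i+1}$ factors change the log-norm by at most $Mn_{i+1}$. Since $L\le M$, we obtain

$$D_{n_i}(\theta)\le(2M\tau+4MC_0/m)\,n_i+o(q),$$

uniformly in $\theta$. Choose $\tau$ small and $m$ large, and put $\varepsilon=\tau^m$. ∎

**Proposition 6.** *For every $\theta$ there are arbitrarily large $n$, and intervals $I_n$ centred at $\theta$ with $|I_n|\to0$, such that:*

*(i) $\sup_{\theta'\in I_n}\|A_n(\theta')-A_n(\theta)\|=o(\|A_n(\theta)\|)$;*

*(ii) for all $\theta'\in I_n$ outside a set of measure $o(|I_n|)$,*

$$\|A_n(\theta')s(\theta')\|\le e^{-Ln/2},\qquad\|A_n(\theta')^{-1}u(\theta'+n\alpha)\|\le e^{-Ln/2}.$$

*Consequently $s$ has no jump point.*

*Proof.* Take $n$ from Lemma 5 with $\eta=c_0/4$, and let $I_n$ have radius $e^{-c_0n/2}$. Statement (i) follows from (3). Statement (ii) follows from Lemma 4 and (6), applied to the cocycle and to its inverse, which has the same constants. The exceptional set has measure at most $2e^{-c_0n}$.

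For $\theta'$ as in (ii), we have $\|A_n(\theta)s(\theta')\|=o(\|A_n(\theta)\|)$. By (4), all these directions $s(\theta')$ are within $o(1)$ of each other. So $\theta$ is not a jump point. ∎

## 4. The cost of a jump

The next lemma needs no base dynamics. Its square root is analogous to the one in Newman's theorem on rational approximation of $|x|$ [N].

**Lemma 7.** *Let $A^{(1)},A^{(2)},\dots$ be $SL(2,\mathbb C)$-valued functions, holomorphic near $|z|\le h$, real on the real axis, and of norm at most $e^M$. Put $P_n=A^{(n)}\cdots A^{(1)}$. Fix $\lambda>0$ and let*

$$R_n=\{x\in[-h,h]:\|P_j(x)\|\ge e^{\lambda j}\text{ for all }j\ge n\}.$$

*Suppose $0$ is a jump point of the limiting contracted direction $s$. Then for every large $n$ there is $r\in[e^{-C_2\sqrt n},e^{-\sqrt n}]$ such that*

$$|[-r,r]\setminus R_n|\ge r/8.$$

*The constant $C_2$ and the threshold for $n$ depend only on $M,h,\lambda,X,Y,r_0$.*

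*Proof.* Suppose the conclusion fails. Then for each $S\in[\sqrt n,C_2\sqrt n]$, the annulus

$$\mathcal A_S=\{e^{-S}/16\le|z|\le e^{-S}\}$$

contains points $x,x'\in R_n$ with $s(x)\in X$ and $s(x')\in Y$. By (4) and (5),

$$\frac{\|P_n(x)s(x)\|}{\|P_n(x)\|}=o(1),\qquad\frac{\|P_n(x')s(x)\|}{\|P_n(x')\|}\ge c.\tag{8}$$

Write $P_n(z)=\sum_{k\ge0}T_kz^k$. Using Hilbert–Schmidt norms, put

$$\varphi(S)=\tfrac12\log\sum_k\|T_k\|^2e^{-2kS}.$$

By Parseval's identity, $0\le\varphi\le Mn+1$. Consider the probability weights $p_k(S)=\|T_k\|^2e^{-2kS-2\varphi(S)}$. Their mean is $m(S)=-\varphi'(S)\ge0$, and their variance is $-m'(S)/2$.

We claim that, for some constant $\delta>0$,

$$m(S-1)-m(S+4)>\delta\qquad(\sqrt n\le S\le C_2\sqrt n).\tag{9}$$

Otherwise the variance is at most $\delta$ at some $S_1\in[S-1,S]$ and at some $S_2\in[S+3,S+4]$. At each of these points the mean is within $\sqrt\delta$ of an integer. The two means differ by at most $\delta$, so for small $\delta$ it is the same integer $k_0$. Thus $\sum_k(k-k_0)^2p_k(S_i)\le2\delta$ for $i=1,2$.

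The Cauchy–Schwarz inequality now gives, at $S'=S_1$ and $S'=S_2$,

$$\sum_{k\ne k_0}\frac{\|T_k\|}{\|T_{k_0}\|}e^{-(k-k_0)S'}\le C\sqrt\delta.$$

By convexity, this holds throughout $[S_1,S_2]$. Since $\log16<3$, the matrix $P_n(z)$ equals $z^{k_0}T_{k_0}$ up to relative error $C\sqrt\delta$ on $\mathcal A_S$. For small $\delta$ this contradicts (8), which proves (9).

The function $m$ is nonnegative and nonincreasing. So (9) gives

$$Mn+1\ge\int_{\sqrt n}^{C_2\sqrt n}m(S)\,dS\ge\frac{\delta(C_2-1)^2}{20}\,n.$$

This is false for large $C_2$. ∎

**Proof of Theorem C.** The inverse cocycle satisfies the same hypothesis, and its contracted direction is $u$.

Apply Markov's inequality and the Borel–Cantelli lemma. For almost every $\omega$ and almost every coordinate line, the set $\{\|A_{-n}\|<e^{\lambda n}\}$ has length at most $e^{-n^\sigma/2}$ on that line, for all large $n$. Since $\sigma>1/2$, the tails of this series are $o(e^{-C\sqrt n})$ for every $C$. By Lemma 7, such a line has no jump point. By Lemma 1, all fibres of $K(\omega)$ are connected.

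The set $K$ is an invariant random compact set. By ergodicity, the set of $(\omega,\theta)$ whose fibre has positive length is either null or conull. If it is conull, $K(\omega)$ almost surely has positive measure.

Suppose it is null. By Furstenberg's theorem on ergodic group extensions [F], $\mathbf P\times\mathrm{Leb}$ is the only invariant measure of the forcing with marginal $\mathbf P$. So the graph measure of $u$ is the only invariant measure on $K$ with that marginal. Its fibre exponent is $-2L<0$.

The random semi-uniform ergodic theorem [JK12, Theorem 2.2] therefore bounds the fibre derivative of the $n$th iterate on $K(\omega)$ by $e^{C(\omega)-cn}$. The fibres are connected, so the maximal fibre diameter of $K(\vartheta^n\omega)$ tends to zero. By stationarity, it vanishes almost surely. A compact graph is the graph of a continuous function. ∎

## 5. Several frequencies

For $d\ge2$, the available large deviation estimates are too weak to contradict Lemma 7 directly. We instead transport many jump points to one line. Together they would need more Riesz mass than the line carries.

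We use the following published results.

- **Large deviations** [DK, Theorem 1.1]. Under the hypotheses of Theorem A with $d\ge2$, there is $\sigma\in(0,1/2)$ such that $|\{D_n>\kappa n/20\}|\le e^{-n^{2\sigma}}$ for large $n$.
- **Semialgebraic complexity** [BPR]. In a fixed number of variables, cylindrical decomposition and quantifier elimination increase complexity at most polynomially. The number of connected components is also polynomial in the complexity. Here complexity means the sum of the degrees of the defining polynomials.
- **The polynomial Yomdin–Gromov lemma** [BN, Theorem 1]. A semialgebraic subset of $[0,1]^k$ of complexity $B\geq 2$ is the union of at most $B^{C(k)}$ images of open unit cubes under $C^1$ maps of norm at most 1.

**Proposition 8.** *Under the hypotheses of Theorem A with $d\ge2$, the support of $\mu^s$ has connected fibres.*

*Proof.* Suppose not. Write $\theta=(t,\xi)\in\mathbb T\times\mathbb T^{d-1}$ and $\alpha=(\alpha_1,\alpha')$. By Lemma 1, we may assume that every line $\mathbb T\times\{\xi\}$ with $\xi\in\Xi_0$ carries a jump point of $s$, where $|\Xi_0|=2\delta_0>0$. These jump points have common $X,Y,r_0$. After a translation, they lie in a compact subset of $(0,1)^d$.

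Call $\xi$ **$n$-good** if, for every $k\ge n$,

$$|\{t:D_j(t,\xi)>\kappa j/20\text{ for some }j\ge k\}|\le e^{-k^\sigma}.$$

By Markov's inequality, the other values of $\xi$ have measure at most $e^{-n^\sigma}$ when $n$ is large.

Take a large integer $N_0$ and put

$$N_i=N_{i-1}^{10(d+1)^2}\ \ (1\le i\le d),\qquad\rho=e^{-(\log N_0)^2},\qquad\ell=\lceil(\log N_0)^{3/\sigma}\rceil.$$

As $N_0\to\infty$, we have $e^{-\ell^\sigma}=o(\rho)$, and $\rho$ is smaller than every fixed power of $1/N_0$. Every fixed power of $\ell$ is $N_0^{o(1)}$.

**Step 1. The jump points lie near an algebraic hypersurface.**

Choose directions $v,v'$ separating $X$ from $Y$. At $\ell$-regular points, (6) gives

$$\langle A_\ell v,A_\ell v'\rangle=\|A_\ell\|^2\big(\det(s,v)\det(s,v')+o(1)\big).$$

When $s\in X\cup Y$, this has modulus at least 2. Its signs for $s\in X$ and $s\in Y$ are opposite.

The left side extends holomorphically to the strip, with bound $e^{2M\ell}$. Truncating its Chebyshev expansion gives a real polynomial $P$ of degree $O(\ell)$ that approximates it within 1 on $[0,1]^d$.

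On an $\ell$-good line, there are $\ell$-regular points of both kinds within $\rho$ of each of our jump points. So $P(\cdot,\xi)$ is not identically zero, and it has a zero within $\rho$ of the jump point.

By cylindrical decomposition, these zeros lie on the graphs of at most $\ell^C$ semialgebraic functions $z_a:[0,1)^{d-1}\to[0,1]$, each of complexity at most $\ell^C$.

**Step 2. Choice of an orbit of lines.**

Put $\xi_j=\xi+j\alpha'$, represented in $[0,1)^{d-1}$, for $0\le j<N_d$. We can choose $\xi$ with the following properties.

(a) The set $\mathcal J=\{j:\xi_j\in\Xi_0\}$ has at least $\delta_0N_d$ elements.

(b) Every $\xi_j$ is $\ell$-good, and every $z_a$ is differentiable at every $\xi_j$.

(c) For all $a,b,j,k$,

$$\|z_a(\xi_j)-z_b(\xi_k)-(j-k)\alpha_1\|_{\mathbb T}\le3\rho\quad\Longrightarrow\quad|\nabla z_a(\xi_j)-\nabla z_b(\xi_k)|\le\sqrt\rho.$$

Indeed, (a) holds on a set of measure at least $\delta_0$, and (b) fails on a set of measure $o(1)$.

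For (c), let $g(\xi)$ be the expression inside the first norm. On each coordinate line, $g$ has at most $\ell^C$ smooth monotone pieces, and its range has length at most 2. On a line in the $i$th direction, the set where $\|g\|_{\mathbb T}\le3\rho$ and $|\partial_ig|>\sqrt\rho/d$ therefore has length at most $\ell^C\sqrt\rho$. So (c) fails on a set of measure at most $N_d^2\ell^C\sqrt\rho=o(1)$.

For $j\in\mathcal J$, let $x_j$ be the jump point on the line $\xi_j$. Choose $a(j)$ with $|x_j-z_{a(j)}(\xi_j)|\le\rho$, and put $t_j=x_j-j\alpha_1$.

**Step 3. Many of the points $t_j$ are separated.**

Fix $j\in\mathcal J$. Define

$$\mathcal C_j=\{k\in\mathcal J:\|t_k-t_j\|_{\mathbb T}\le\rho\},\qquad p=\nabla z_{a(j)}(\xi_j),\qquad\mathbf n=\frac{(1,-p)}{|(1,-p)|}.$$

By (c), each $\xi_k$ with $k\in\mathcal C_j$ lies in the semialgebraic set $\{|\nabla z_{a(k)}-p|\le\sqrt\rho\}$. Cover these sets by $\ell^C$ charts using the Yomdin–Gromov lemma. On each chart, $z_a(\xi)-p\cdot\xi$ varies by at most $C\sqrt\rho$. This is the argument of Yomdin's quantitative Sard theorem.

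Divide $\mathcal C_j$ into at most $\ell^C$ classes, according to the branch and the chart. If $k,k'$ are in one class, the vector

$$(z_a(\xi_k)-z_a(\xi_{k'}),\ \xi_k-\xi_{k'})\in[-1,1]^d$$

equals $(k-k')\alpha+O(\rho)$ modulo $\mathbb Z^d$, and its component along $\mathbf n$ is $O(\sqrt\rho)$.

Write $\pi(k,m)=k\alpha+m$ for $(k,m)\in\mathbb Z\times\mathbb Z^d$, and set

$$\Lambda_i=\{w=(k,m):|k|\le N_i,\ |\pi w|_\infty\le2,\ |\mathbf n\cdot\pi w|\le\rho^{1/3}\}.$$

We have shown that if $k,k'$ are in one class and $|k-k'|\le N_i$, then $k-k'$ is the first coordinate of an element of $\Lambda_i$.

Let $w_1,\dots,w_d\in\mathbb Z^{d+1}$ be independent vectors of size $O(N_i)$. Then

$$\det(\pi w_1,\dots,\pi w_d)=\det\big((1,-\alpha),w_1,\dots,w_d\big)$$

is a nontrivial integer combination of $1,\alpha_1,\dots,\alpha_d$, with coefficients $O(N_i^d)$. The Diophantine condition gives

$$|\det(\pi w_1,\dots,\pi w_d)|\ge cN_i^{-d(d+1)}.\tag{10}$$

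If all these vectors were in $\Lambda_i$, the determinant would be $O(\rho^{1/3})$. So the span of each $\Lambda_i$ has dimension at most $d-1$. The $d+1$ spans are nested, so $\operatorname{span}\Lambda_i=\operatorname{span}\Lambda_{i-1}$ for some $i=i(j)\in\{1,\dots,d\}$.

Choose a basis of this space from $\Lambda_{i-1}$, and complete it to $d$ independent vectors using standard basis vectors. Their images under $\pi$ are bounded. By (10) and Cramer's rule, every element of $\Lambda_i$ has coefficients $O(N_{i-1}^{d(d+1)})$ in this basis. Its first coordinate therefore has modulus at most $N_{i-1}^{(d+1)^2}=N_i^{1/10}$.

It follows that $\mathcal C_j$ has at most $\ell^C(N_i^{1/10}+1)\le N_i^{1/5}$ elements in any block of $N_i$ consecutive integers.

By (a) and the pigeonhole principle, there are $i$ and a block $[j_0,j_0+N)\subset[0,N_d)$, with $N=N_i$, containing at least $\delta_0N/d$ indices $j\in\mathcal J$ with $i(j)=i$. A greedy selection gives a subset $\mathcal J'$ of this block such that

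$$|\mathcal J'|\ge cN^{4/5},\qquad\|t_j-t_k\|_{\mathbb T}>\rho\quad(j\ne k\text{ in }\mathcal J').\tag{11}$$

**Step 4. Counting Riesz mass.**

Let $j\in\mathcal J'$. Lemma 7, with $\lambda=L-\kappa$, gives $r_j\in[e^{-C_2\sqrt N},e^{-\sqrt N}]$ such that the points that are not $N$-regular occupy measure at least $r_j/8$ in $[x_j-r_j,x_j+r_j]\times\{\xi_j\}$.

Since $\xi_j$ is $\ell$-good, failures at times beyond $N^{1/\sigma}$ occupy measure at most $e^{-N}$. So on a subset of measure at least $r_j/10$, each point $\theta$ has some $n\in[N,N^{1/\sigma}]$ with $D_n(\theta)>\kappa n$.

Let $m$ be the power of two in $[2n,4n)$. By (2),

$$D_m(\theta-(j-j_0)\alpha)\ge\kappa m/5.\tag{12}$$

The translated point lies on the line $\xi_{j_0}$, in the interval $I_j$ of radius $r_j$ centred at $t_j+j_0\alpha_1$.

Apply Lemma 2 to $w=W_m(\cdot,\xi_{j_0})/m$. Outside a set of measure $e^{-m^\sigma}=o(\rho)$, we have $w_\rho\ge w\ge L-\kappa/20$. The Lipschitz bound then gives $w_\rho\ge L-\kappa/10$ everywhere. So $g_\rho\ge\kappa/10$ at every point satisfying (12).

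Sum the functions $g_\rho$ over the $O(\log N)$ possible values of $m$. The result is

$$\Phi(t)=\int\log^+\frac\rho{|e(t)-\zeta|}\,d\nu(\zeta),\qquad\nu(\mathbb C)\le C\log N.$$

The mean of $\Phi$ on each $I_j$ is at least $\kappa/200$.

On the other hand, fix $\zeta$. By (11), and since $r_j=o(\rho)$, the integrand is nonzero on at most one $I_j$. Its mean there is at most $C\log(1/r_j)\le C\sqrt N$. Summing the means gives

$$N^{4/5}\le C\sqrt N\log N,$$

which is false for large $N_0$. ∎

## 6. Proof of Theorem A

The fibres of $K=\operatorname{supp}\mu^s$ are connected by Lemma 1 and Propositions 6 and 8.

**The strip.** Suppose $f$ is not minimal. The set $\{\theta:K_\theta=\mathbb P^1\}$ is closed, invariant and proper, so it is empty. Thus every fibre is a proper closed arc.

The complement of $K$ has a continuous section. To see this, cover $\mathbb T^d$ by finitely many open sets, on each of which some constant direction avoids $K$. Average these directions inside the open arc $\mathbb P^1\setminus K_\theta$, using a partition of unity. The result is continuous, because a compact arc that misses $K_\theta$ also misses all nearby fibres.

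Measure the fibre coordinate $y$ from this section. Then

$$K=\{a(\theta)\le y\le b(\theta)\}\subset\mathbb T^d\times(0,1),$$

where $a$ is lower and $b$ is upper semicontinuous.

Choose the lift $F_\theta:\mathbb R\to\mathbb R$ of each fibre map that carries $[a(\theta),b(\theta)]$ onto $[a(\theta+\alpha),b(\theta+\alpha)]$. By compactness of $K$, this choice is continuous in $\theta$. So $f$ has a lift $F$ to $\mathbb T^d\times\mathbb R$ with bounded orbits. Returning to the original coordinate shows that $A$ is null-homotopic and that the rotation number is $k\cdot\alpha$, where $k$ is the degree of the section.

The graphs of $a$ and $b$ are invariant, so each equals $u$ or $s$ almost everywhere. Almost every fibre contains the two distinct points $u,s$. Hence $\{a,b\}=\{u,s\}$ almost everywhere.

By minimality, the graph of $b$ is dense in $K$. So $K_\theta$ is a point wherever $b$ is continuous, and this holds on a residual set.

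**Dimensions.** In both cases $K$ has positive Lebesgue measure. It lies in the closure of the graph of $u$, which therefore has box dimension $d+1$.

For small $\delta>0$, let $G=\{\theta:W_j(\theta)\ge(L-\delta)j\text{ for all }j\ge n_0\}$. These sets exhaust almost all of $\mathbb T^d$ as $n_0\to\infty$. For $\theta,\theta'\in G$ and $n\ge n_0$, estimates (1) and (3)–(5) give

$$|\det(s(\theta),s(\theta'))|\le Ce^{2\delta n}\big(e^{-2(L-\delta)n}+|\theta-\theta'|\big).$$

So $s|_G$ is Hölder with exponent $\gamma=1-\delta/(L-\delta)$. Over density points of $G$, the upper local dimension of $\mu^s$ is therefore at most $d/\gamma$. The lower local dimension is at least $d$, since $\mu^s$ projects to Lebesgue measure.

Let $\delta\to0$. The same argument for the inverse cocycle treats $\mu^u$. ∎

## 7. Proof of Theorem B

Part (a) was proved in Section 3. Suppose $K$ is a strip, and keep the notation of Section 6. Reversing orientation and the family parameter if necessary, assume $a=s$ and $b=u$ almost everywhere. Put

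$$U=\{(\theta,y):b(\theta)<y<a(\theta)+1\}.$$

This open $F$-invariant set is a copy of the complement of $K$. Lifts act on functions by $(F\gamma)(\theta+\alpha)=F_\theta(\gamma(\theta))$.

**Lemma 9.** *Let $\gamma$ be a continuous section of $U$. Every point of $U$ has a positive iterate strictly below $\gamma$ and a negative iterate strictly above $\gamma$.*

*Proof.* Represent the point by $(\theta,v)$, with $v$ a unit vector. The constant direction $v$ defines a continuous section $y(\cdot)$ of $U$ near $\theta$.

Take $n$ and $I_n$ from Proposition 6. Represent $\gamma(\theta'+n\alpha)$ by a unit vector $v'(\theta')$, continuously on $I_n$. The oscillation of $v'$ tends to zero. Both $v$ and $v'$ stay a fixed positive distance from the corresponding fibres of $K$.

Choose a Lebesgue-typical $\theta'\in I_n$ satisfying Proposition 6(ii). By (4), $\|A_n(\theta')v\|\ge c\|A_n(\theta')\|$. Also,

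$$|\det(A_n(\theta')v,\ u(\theta'+n\alpha))|\le e^{-Ln/2}.$$

So the direction of $A_n(\theta')v$ is within $o(1)$ of $u(\theta'+n\alpha)$, and therefore

$$|\det(A_n(\theta')v,\ v'(\theta'))|\ge c\|A_n(\theta')\|.$$

By Proposition 6(i), this determinant vanishes nowhere on $I_n$. Hence $F^n_{\theta''}(y(\theta''))-\gamma(\theta''+n\alpha)$ has constant sign for $\theta''\in I_n$.

We compute the sign at $\theta'$. With suitable signs for the unit vectors, the arc from $u$ to $s+1$ consists of the directions $u+xs$ with $x>0$, and $x$ increases along the arc. The matrix $A_n(\theta')$ multiplies this coordinate by

$$\|A_ns\|/\|A_nu\|\le e^{-Ln}.$$

The coordinates of $v$ and $v'$ are bounded away from zero and infinity. So the sign is negative for large $n$.

The second assertion follows by reversing time and orientation. ∎

**Proof of (b).** Fix a continuous section $\gamma$ of $U$. By Lemma 9 and compactness, there is $N$ with $\max_{1\le n\le N}F^{-n}\gamma>\gamma$. This remains true with $G=F+\varepsilon$ in place of $F$, for small $\varepsilon>0$. Put

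$$\Gamma=\max_{0\le n<N}G^{-n}\gamma.$$

For small $\varepsilon$, this is a continuous section of $U$. It satisfies $G^{-1}\Gamma\ge\Gamma$, so

$$F\Gamma\le\Gamma-\varepsilon.\tag{13}$$

The decreasing limit of $F^k\Gamma$ is an invariant graph below $\Gamma$. By Lemma 9, it contains no point of $U$, so it equals $b$ everywhere. Likewise, $F^{-k}\Gamma$ increases to $a+1$.

The closed annuli between $F^{k+1}\Gamma$ and $F^k\Gamma$, for $k\in\mathbb Z$, therefore form a locally finite tiling of $U$. Map the annulus with $k=0$ fibrewise affinely onto $\mathbb T\times[-1,0]$, and extend equivariantly. This gives the conjugacy. ∎

**Proof of (c).** If $A$ is uniformly hyperbolic, both conditions hold. So assume it is not.

Suppose $f$ is not minimal. For small $t>0$, let $G$ be the lift of the projective map of $A^t$ that is close to $F$. By (13) and monotonicity,

$$G\Gamma<\Gamma,\qquad G\ge F,\qquad G^2\ge F^2+\varepsilon'$$

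for some $\varepsilon'>0$.

The set $\{b-a<\varepsilon'\}$ is open and nonempty, since $K$ is pinched. So there is $N$ such that every base orbit visits it at some time in $[2,N]$. At that time, the $G$-orbit started on $a$ is strictly above $b$, and it stays above $b$ afterwards. Thus $G^Na>b$.

Write $a$ as an increasing limit of continuous functions $\gamma_k>\Gamma-1$. The open sets $\{G^N\gamma_k>b\}$ increase and cover $\mathbb T$. So for some $k$,

$$\gamma_k<G^N\gamma_k<G^N\Gamma<\Gamma<\gamma_k+1.$$

The continuous cone field $[\gamma_k,\Gamma]$ is mapped strictly inside itself by $A_N^t$. Hence $A^t$ is uniformly hyperbolic.

The converse is classical, and we include the argument. Suppose $A^t$ is uniformly hyperbolic for $0<t\le t_0$; the other side is symmetric. Measure angles from its stable section at $t_0$. We obtain continuous families of lifts $F^t$ for $0\le t\le t_0$, and invariant sections $s^t<u^t<s^t+1$ for $t>0$.

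If $t'>t$ is close to $t$, then $u^{t'}$ lies in the basin of $u^t$, and $F^tu^{t'}\le u^{t'}$. Iterating gives $u^t\le u^{t'}$. Similarly, $s^t\ge s^{t'}$.

The compact strips $[s^t,u^t]$ therefore decrease as $t\downarrow0$. Their intersection projects to a nonempty, proper, compact $f$-invariant set. So $f$ is not minimal. ∎
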